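\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{H\"older continuity of spectral measures of non-amenable unimodular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
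Let $\mu$ be the expected spectral measure of a unimodular random tree whose degrees are bounded and at least three. We prove that the distribution function of $\mu$ is locally H\"older continuous outside an explicit finite set. No independence is assumed. The same holds for all uniformly non-amenable unimodular trees of bounded degree, and for supercritical Galton--Watson trees of bounded degree without leaves. Previously it was known that these measures have only finitely many atoms. Together with a lower bound for determinants of algebraic matrices, our estimate gives a modulus of continuity for the continuous part of $\mu$ on the whole line, which is optimal up to a doubly logarithmic factor. For supercritical percolation on a regular tree, we show that $\mu$ is H\"older continuous at an energy if and only if that energy satisfies a Liouville inequality with respect to the eigenvalues of finite trees.
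\end{abstract}

\section{Introduction}

Kesten \cite{Kesten} computed in 1959 the spectral measure of the regular tree. In degree at least three it has a bounded density. The natural irregular counterparts of the regular tree are the unimodular random trees $(T,o)$ of \cite{AL}, which are the local limits of finite graphs of large girth \cite{Elek,BLS}. If the degrees are bounded and $A$ is the adjacency operator of $T$, the \emph{spectral measure} of $(T,o)$ is
\[
 \mu(I)=\Ex\,\langle \one_I(A)\delta_o,\delta_o\rangle .
\]
It is the limit of the eigenvalue distributions of the approximating graphs.

This measure can be very irregular. Every totally real algebraic integer is an eigenvalue of a finite tree \cite{Salez15}, and for percolation on a regular tree $\mu$ has infinitely many atoms. Bordenave, Sen and Vir\'ag \cite{BSV} gave criteria for the existence of a continuous part. They asked whether a Galton--Watson tree of bounded degree without leaves has only finitely many atoms, and more generally how regular the spectral measure of a non-amenable graph is \cite[Section 1.7]{BSV}. The first question was answered by Salez. Write $\Sigma_k$ for the finite set of all eigenvalues of trees with at most $k$ vertices.

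\begin{theorem}[Salez \cite{Salez20}]\label{thm:salez}
If the degrees of a unimodular tree lie between $d\ge3$ and $\Delta$, then every atom of $\mu$ is an eigenvalue of a tree with fewer than $(\Delta-2)/(d-2)$ vertices. The spectral measure of a unimodular Galton--Watson tree of bounded degree without leaves has finitely many atoms.
\end{theorem}

This leaves open the regularity of the continuous part, and the general estimates which are available are logarithmic. On $\Z^n$ there is the log-H\"older bound of Craig and Simon \cite{CS}, which is optimal already on $\Z$ \cite{GK}. Bordenave \cite{Bordenave} has recently obtained logarithmic bounds for invariant operators on many other graphs. At a fixed algebraic number $\lambda$, L\"uck's determinant argument \cite{Lueck}, extended to algebraic coefficients by Dodziuk, Linnell, Mathai, Schick and Yates \cite{DLMSY}, gives
\[
 \mu\bigl(\{x: 0<\abs{x-\lambda}<\eta\}\bigr)\le C_\lambda/\log(1/\eta);
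\]
see also \cite{Veselic,Thom}. The constant grows with the degree of $\lambda$. To our knowledge, no H\"older estimate was known for the class of trees in Theorem \ref{thm:salez}.

Our main result is that, outside a finite set, non-amenability turns the logarithm into a power.

\begin{theorem}\label{thm:main}
Let $(T,o)$ be a unimodular tree with degrees between $d\ge3$ and $\Delta$, and put $\Sigma=\Sigma_{(\Delta-2)/(d-2)}$. There are $C,c>0$, depending only on $\Delta$, such that for $0<\gamma\le\frac12$ and every $E\in\R$ with $\dist(E,\Sigma)\ge\gamma$,
\begin{equation}\label{eq:holder}
 \mu([E-\eta,E+\eta])\le C\,\eta^{c/\log(1/\gamma)}\qquad(0<\eta\le1).
\end{equation}
\end{theorem}

For example, if $\Delta<2d-2$ then $\mu$ is locally H\"older continuous on $\R\setminus\{0\}$. In all cases the continuous part of $\mu$ vanishes on sets of Hausdorff dimension zero.

\begin{theorem}\label{thm:gw}
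Let $(T,o)$ be a unimodular Galton--Watson tree whose degree distribution is supported on $\{2,\dots,\Delta\}$ and is not concentrated at $2$. Then there are $k$, $C$ and $c>0$ such that the conclusion of Theorem \ref{thm:main} holds with $\Sigma=\Sigma_k$.
\end{theorem}

Both are special cases of Theorem \ref{thm:general}. That theorem allows edge weights and potentials, so it covers the Laplacian and the simple random walk. It also applies to every unimodular tree of bounded degree whose Cheeger constant is bounded below.

Near $\Sigma$ the determinant bound complements \eqref{eq:holder}, and the two together give a modulus of continuity on the whole line.

\begin{theorem}\label{thm:global}
In the situation of Theorem \ref{thm:main} or Theorem \ref{thm:gw}, there is $C$ such that for all $E\in\R$ and $0<\eta<\frac1{20}$,
\[
 \mu([E-\eta,E+\eta]\setminus\Sigma)\le C\,\frac{\log\log(1/\eta)}{\log(1/\eta)} .
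\]
\end{theorem}

For percolation no finite exceptional set exists, but we can say exactly where a power bound holds.

\begin{theorem}\label{thm:perc}
Let $T$ be the cluster of the root in bond percolation on the $\Delta$-regular tree, with parameter $1/(\Delta-1)<p<1$. For $E\in\R$ the following are equivalent.
\begin{enumerate}
\item There are $C,\alpha>0$ with $\mu([E-\eta,E+\eta])\le C\eta^\alpha$ for all $\eta>0$.
\item There is $\gamma>0$ such that $\abs{E-\lambda}\ge\gamma^{m}$ for every $m$ and every eigenvalue $\lambda$ of a tree with $m$ vertices and degrees at most $\Delta$.
\end{enumerate}
Both hold for every algebraic number $E$ which is not an atom of $\mu$.
\end{theorem}

The next proposition shows the limits of such results. The exceptional set in Theorem \ref{thm:main} cannot be replaced by the set of atoms, Theorem \ref{thm:global} is optimal for that class of trees up to the factor $\log\log(1/\eta)$, and there is no universal H\"older exponent.

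\begin{proposition}\label{prop:examples}
\mbox{}
\begin{enumerate}
\item Let $\omega(\eta)>0$ tend to $0$ as $\eta\to0$. There is a unimodular tree with degrees $3$ and $4$ such that $\mu$ has no atoms and
\[
 \limsup_{\eta\to0}\ \mu([-\eta,\eta])\,\frac{\log(1/\eta)}{\omega(\eta)}=\infty .
\]
\item For $\Delta\ge7$ there are a unimodular tree with degrees $3$ and $\Delta$, and a number $E$ which is not an eigenvalue of any finite tree, such that $\eta^{-\alpha}\mu([E-\eta,E+\eta])$ is unbounded whenever $\alpha>2\log2/\log\frac{\Delta-2}{2}$.
\end{enumerate}
\end{proposition}

We do not determine the best exponent in \eqref{eq:holder}, nor whether the factor $\log\log(1/\eta)$ is needed. Our argument uses that every edge separates the graph, so it does not answer the question of \cite{BSV} for graphs with cycles.

Salez expresses the mass of an atom through the density of certain finite clusters and the density of their boundary. In Section \ref{sec:holder} we prove a stable form of this count for the level sets of the imaginary part of the Green function at a non-real energy. Expansion then forces the density of these sets to decrease geometrically with the level, much as it forces the density of unmatched vertices to decrease in \cite{LN}. Section \ref{sec:algebraic} contains the arithmetic arguments, Section \ref{sec:finite} an application to finite graphs, and Section \ref{sec:examples} the examples.

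\section{Notation and Preliminaries}

\subsection{Weighted trees}

Fix $\Delta\ge2$ and $K\ge1$. A \emph{weighted tree} is a finite or infinite tree $T$ with degrees at most $\Delta$, together with real numbers $a_{xy}=a_{yx}$ on its edges and $V_x$ on its vertices such that $K^{-1}\le\abs{a_{xy}}\le K$ and $\abs{V_x}\le K$. It carries the self-adjoint operator
\[
 (Hf)(x)=V_xf(x)+\sum_{y\sim x}a_{xy}f(y)
\]
on $l^2(T)$, with $\norm H\le R:=K(\Delta+1)$. The adjacency operator is the case $a=1$, $V=0$.

A \emph{subtree} is a non-empty connected set of vertices. For a subtree $Q$, let $H_Q$ be the compression of $H$ to $l^2(Q)$. If $Q$ is finite, let $e(Q)$ be the number of edges with exactly one endpoint in $Q$. As $Q$ spans $\abs Q-1$ edges,
\begin{equation}\label{eq:boundary}
 e(Q)=2+\sum_{x\in Q}(\deg x-2).
\end{equation}

A random rooted weighted tree $(T,o)$ is \emph{unimodular} if it satisfies the mass transport principle
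\[
 \Ex\sum_xF(T,o,x)=\Ex\sum_xF(T,x,o)
\]
for every non-negative measurable isomorphism invariant function $F$. This property is preserved when independent uniform labels are attached to the vertices \cite{AL}. We put $\mu(I)=\Ex\langle\one_I(H)\delta_o,\delta_o\rangle$.

For $0<h\le1$ and $L\ge1$ let
\[
 q_L=\Prob\bigl(o\text{ lies in a finite subtree $Q$ with $\abs Q\ge L$ and $e(Q)<h\abs Q$}\bigr).
\]
If the Cheeger constant of $T$ is almost surely at least $h$, then $q_L=0$ for all $L$.

\subsection{Densities of invariant sets}

A set $S$ of vertices is \emph{invariant} if it is a measurable, isomorphism equivariant function of the unrooted weighted tree. Its \emph{density} is $\dens(S)=\Prob(o\in S)$. We write $\partial S$ for the set of vertices outside $S$ which have a neighbor in $S$, $\deg_S x$ for the number of neighbors of $x$ in $S$, and $S(x)$ for the component of $x$ in $S$. Put
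\begin{align*}
 \kappa(S)&=\Ex\bigl[\one_{o\in S}/\abs{S(o)}\bigr],\\
 \beta(S)&=\Ex\bigl[\one_{o\in S}(\deg o-\deg_So)\bigr],\\
 \sigma(S)&=\tfrac12\Ex\bigl[\one_{o\in S}\deg_So\bigr]-\dens(S)+\kappa(S).
\end{align*}
By mass transport, an expectation at the root is unchanged if the integrand is averaged over the finite components. Thus $\kappa(S)$ is the density of finite components of $S$, and $\beta(S)$ is the density of edges leaving $S$. Counting these edges at their other endpoint gives
\begin{equation}\label{eq:beta}
 \beta(S)\le\Delta\dens(\partial S).
\end{equation}
The quantity $\sigma(S)$ measures the branching of the infinite components.

\begin{lemma}\label{lem:iso}
For every invariant set $S$ we have $\sigma(S)\ge0$. If every component of $S\cup\partial S$ has at least $L$ vertices, then
\[
 h\,(\dens(S)-q_L)\le2\sigma(S)+2\Delta\dens(\partial S).
\]
\end{lemma}

\begin{proof}
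Let $U$ be an invariant set and $n\ge L$. In each infinite component of $U$, choose a maximal set of points with mutual distances greater than $2n$, greedily in the order of independent uniform labels. Assign each vertex of the component to the nearest chosen point, breaking ties by the labels of these points. The resulting cells are finite subtrees with at least $n$ vertices. Together with the finite components, they partition $U$.

For $o\in U$ let $Q$ be the piece containing $o$, and put $\kappa_n=\Ex[\one_{o\in U}/\abs Q]$. Then $\kappa(U)\le\kappa_n\le\kappa(U)+1/n$. Averaging over the pieces and using \eqref{eq:boundary}, we get
\begin{align*}
 \tfrac12\Ex[\one_{o\in U}\deg_Uo]&\ge\dens(U)-\kappa_n,\\
 \Ex\bigl[\one_{o\in U}\,e(Q)/\abs Q\bigr]&=\Ex[\one_{o\in U}(\deg o-2)]+2\kappa_n .
\end{align*}
With $U=S$ and $n\to\infty$, the first line gives $\sigma(S)\ge0$.

Now take $U=S\cup\partial S$. All pieces have at least $L$ vertices, so the left side of the second line is at least $h(\dens(S)-q_L)$. Every finite component of $U$ contains a component of $S$, so $\kappa(U)\le\kappa(S)$. Hence the limit of the right side is at most
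\[
 \Ex[\one_{o\in S}(\deg o-2)]+2\kappa(S)+\Delta\dens(\partial S)
 =2\sigma(S)+\beta(S)+\Delta\dens(\partial S).
\]
It remains to apply \eqref{eq:beta}.
\end{proof}

\subsection{Galton--Watson trees}

In the unimodular Galton--Watson tree with degree distribution $P$, the degree of the root has law $P$. Independently, every other vertex has $i$ children with probability proportional to $(i+1)P(i+1)$. The tree is \emph{supercritical} if this offspring law has mean greater than one. The trees of Theorems \ref{thm:gw} and \ref{thm:perc} are of this kind. The next lemma is a form of the anchored expansion proved by Chen and Peres \cite{CP}.

\begin{lemma}\label{lem:gw}
For a supercritical unimodular Galton--Watson tree with degrees at most $\Delta$, there are $h,b>0$ such that
\begin{equation}\label{eq:anchored}
 q_L\le b^{-1}e^{-bL}\qquad\text{for all }L\ge1.
\end{equation}
\end{lemma}

\begin{proof}
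Order the children of each vertex. Given $X\subset\{1,\dots,m\}\times\{1,\dots,\Delta\}$, explore $T$ breadth first, discarding the $j$th child of the $i$th explored vertex whenever $(i,j)\in X$. Let $\xi_i$ be the number of children of the $i$th explored vertex, including the discarded ones. If the exploration stops, continue the sequence with independent samples of the offspring law. Then $\xi_2,\xi_3,\dots$ are independent, identically distributed and bounded, with mean greater than one.

A subtree $Q\ni o$ with $m$ vertices is the outcome of this exploration for some $X$ with $\abs X=e(Q)$, and then $\xi_1+\dots+\xi_m=m-1+e(Q)$. So if $e(Q)<hm$, then $\xi_2+\dots+\xi_m\le(1+h)m$ for some $X$ with $\abs X<hm$.

For fixed $X$, Hoeffding's inequality bounds the probability of this by $C_0e^{-c_0m}$, with $C_0,c_0>0$ independent of $h$ once $h$ is small. The number of sets $X$ with $\abs X<hm$ is at most $e^{c_0m/2}$ if $h$ is small enough. Now sum over $m\ge L$.
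\end{proof}

\section{H\"older estimates}\label{sec:holder}

\subsection{The general result}

\begin{theorem}\label{thm:general}
Let $(T,o)$ be a unimodular weighted tree. Let $0<h\le1$, $k=8\Delta(\Delta+1)/h$, $E\in\R$ and $0<\gamma\le\frac12$. Assume that one of the following holds, where the statements about $T$ hold almost surely and $Q$ ranges over its finite subtrees.
\begin{enumerate}
\item\label{case:cheeger} $e(Q)\ge h\abs Q$ for all $Q$, and $\dist(E,\spec H_Q)\ge\gamma$ whenever $e(Q)\le\Delta$.
\item\label{case:leafless} \eqref{eq:anchored} holds, all degrees are at least $2$, and $\dist(E,\spec H_Q)\ge\gamma$ whenever $\abs Q\le k$.
\item\label{case:liouville} \eqref{eq:anchored} holds, and $\dist(E,\spec H_Q)\ge\gamma^{\abs Q}$ for all $Q$.
\end{enumerate}
Then \eqref{eq:holder} holds, with $C,c>0$ depending only on $\Delta$, $K$, $h$ and, in the last two cases, $b$.
\end{theorem}

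If the weights take finitely many values, the conditions in cases \ref{case:cheeger} and \ref{case:leafless} only ask that $E$ keep distance $\gamma$ from a finite set.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gw}]
If all degrees are at least $d\ge3$, then $e(Q)\ge(d-2)\abs Q+2$ by \eqref{eq:boundary}. So $e(Q)\le\Delta$ implies $\abs Q\le(\Delta-2)/(d-2)$, and case \ref{case:cheeger} applies with $h=1$. Theorem \ref{thm:gw} follows from Lemma \ref{lem:gw} and case \ref{case:leafless}.
\end{proof}

The rest of this section proves Theorem \ref{thm:general}. We may assume $\abs E\le R+1$. Fix $0<\eta\le1$, put $z=E+i\eta$ and $G=(H-z)^{-1}$, and define
\[
 v_x=\sqrt\eta\,G\delta_x\in l^2(T),\qquad g_x=\norm{v_x}^2=\Imag G_{xx}\in(0,1/\eta].
\]
The number $\eta g_o$ is the integral of $\eta^2/((x-E)^2+\eta^2)$ against the spectral measure of $\delta_o$, and $\eta g_o\le1$. Therefore, for every $t>0$,
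\begin{equation}\label{eq:reduction}
 \mu([E-\eta,E+\eta])\le2\eta\,\Ex g_o\le2\eta t+2\,\Prob(g_o>t).
\end{equation}
We shall bound the tail of $g_o$ independently of $\eta$.

\subsection{Three local inequalities}

The statements of this subsection are deterministic. Put $B=2R+2$.

\begin{lemma}\label{lem:equation}
Let $y$ be a vertex and $s\ge1$. Let $J$ be a set of vertices such that $g_x\le s$ for all $x\notin J$ with $\dist(x,y)\le1$. Then
\[
 \Bigl\lVert\sum_{x\in J}(H-E)_{xy}\,v_x\Bigr\rVert\le B\sqrt s .
\]
\end{lemma}

\begin{proof}
The sum over all $x$ equals $\sqrt\eta\,G(H-E)\delta_y$, which has norm at most $1$. The omitted terms have total norm at most $(2R+1)\sqrt s$.
\end{proof}

For neighbors $x$ and $y$, let $T_{xy}$ be the component of $y$ after removal of the edge $xy$, and put
\[
 p_{xy}=\norm{\one_{T_{xy}}v_x}^2/g_x .
\]
For fixed $x$ the sets $T_{xy}$ are disjoint, so
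\begin{equation}\label{eq:substochastic}
 \sum_{y\sim x}p_{xy}\le1 .
\end{equation}

\begin{lemma}\label{lem:edge}
For every edge $xy$ we have $p_{xy}+p_{yx}\ge1-K/(2\sqrt{g_xg_y})$.
\end{lemma}

\begin{proof}
Write $a=a_{xy}$, $X=T_{yx}\ni x$ and $Y=T_{xy}\ni y$. Put
\begin{align*}
 \varphi&=\sqrt\eta\,(H_X-z)^{-1}\delta_x, & m&=(H_X-z)^{-1}_{xx},\\
 \varphi'&=\sqrt\eta\,(H_Y-z)^{-1}\delta_y, & m'&=(H_Y-z)^{-1}_{yy}.
\end{align*}
Then $\varphi\perp\varphi'$, $\norm\varphi^2=\Imag m$ and $\norm{\varphi'}^2=\Imag m'$. The number $w=1-a^2mm'$ satisfies
\[
 \abs w\ge\abs m\,\abs{\Imag(m^{-1}-a^2m')}
 =\frac{\Imag m}{\abs m}+a^2\abs m\Imag m'\ge2\abs a\,\norm\varphi\,\norm{\varphi'} .
\]
Since $(H-z)\varphi=\sqrt\eta\,(\delta_x+am\delta_y)$ and $(H-z)\varphi'=\sqrt\eta\,(\delta_y+am'\delta_x)$, we have
\[
 v_x=w^{-1}(\varphi-am\varphi'),\qquad v_y=w^{-1}(\varphi'-am'\varphi).
\]
Hence $\norm{v_x\wedge v_y}=\norm\varphi\,\norm{\varphi'}/\abs w\le K/2$.

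Let $P_x$ and $P_y$ be the orthogonal projections onto the lines through $v_x$ and $v_y$. Their difference has rank at most two and eigenvalues $\pm\tau$, where $\tau=\norm{v_x\wedge v_y}/\sqrt{g_xg_y}$. Thus
\[
 p_{xy}+p_{yx}-1=\tr\bigl(\one_Y(P_x-P_y)\bigr)\ge-\tau. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:star}
Let $x_1,\dots,x_m$, with $m\ge1$, be distinct neighbors of $y$, and let $0\le\rho\le1$. If
\[
 \Bigl\lVert\sum_ia_{x_iy}v_{x_i}\Bigr\rVert\le\rho\Bigl(\sum_ia_{x_iy}^2\,g_{x_i}\Bigr)^{1/2},
\]
then $\sum_ip_{x_iy}\ge1-8\Delta\rho$.
\end{lemma}

\begin{proof}
Let $u_i=v_{x_i}/\sqrt{g_{x_i}}$. The restriction of $u_i$ to $T_{yx_i}$ is non-zero, because $G_{x_ix_i}\ne0$. Let $e_i$ be this restriction, normalized. The $e_i$ have disjoint supports, so they are orthonormal, and $\abs{\langle u_i,e_i\rangle}^2=1-p_{x_iy}$.

By assumption there are real numbers $c_i$ with $\sum c_i^2=1$ such that $r=\sum c_iu_i$ has norm at most $\rho$. The vectors $u_i'=u_i-c_ir$ satisfy $\sum c_iu_i'=0$. So the orthogonal projection $P$ onto their span has rank at most $m-1$, and $\sum\norm{Pe_i}^2\le m-1$. Moreover,
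\[
 \abs{\langle u_i,e_i\rangle}\le\abs{\langle u_i',Pe_i\rangle}+\abs{c_i}\rho\le(1+\rho)\norm{Pe_i}+\abs{c_i}\rho .
\]
It follows that
\[
 m-\sum_ip_{x_iy}\le\bigl((1+\rho)\sqrt{m-1}+\rho\bigr)^2
 \le\bigl(\sqrt{m-1}+2\rho\sqrt m\bigr)^2\le m-1+8m\rho. \qedhere
\]
\end{proof}

\subsection{Growth of level sets}

We now use the hypotheses of Theorem \ref{thm:general}. Put
\[
 M=\bigl(8\Delta KBk\,\gamma^{-k}\bigr)^2,\qquad\theta=\frac1{2k(\Delta+1)} .
\]

\begin{definition}
A set $S$ of vertices is \emph{$t$-closed} if $g_x>t$ for all $x\in S$, and $S$ contains every vertex $x$ with $g_x>t$ and $\dist(x,S)\le2$. A finite subtree $Q$ is \emph{resonant} if $\dist(E,\spec H_Q)<\gamma^k$.
\end{definition}

In case \ref{case:cheeger}, a resonant subtree has $e(Q)\ge\Delta+1$. In cases \ref{case:leafless} and \ref{case:liouville}, it has $\abs Q>k$.

\begin{proposition}\label{prop:growth}
Let $t\ge M$, and let $S$ be an invariant $t$-closed set such that every component of $S\cup\partial S$ has at least $L$ vertices. Then the set
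\[
 D=\{x\notin S:\ \dist(x,S)\le2,\ g_x>t/M\}
\]
satisfies $\dens(D)\ge\theta\dens(S)-q_L$.
\end{proposition}

\begin{proof}
Let $N$ be the set of vertices at distance at most $1$ from $D$. By mass transport, $\dens(N)\le(\Delta+1)\dens(D)$.

\emph{Boundary vertices.} Let $y\in\partial S\setminus N$. Then $g\le t/M$ at $y$ and at all its neighbors outside $S$. By Lemma \ref{lem:equation},
\[
 \Bigl\lVert\sum_{x\in S,\,x\sim y}a_{xy}v_x\Bigr\rVert\le B\sqrt{t/M},
\]
whereas each term has norm greater than $\sqrt t/K$. So Lemma \ref{lem:star} applies with $\rho=KB/\sqrt M\le1/(8\Delta k)$, and gives
\begin{equation}\label{eq:atboundary}
 \sum_{x\in S,\,x\sim y}p_{xy}\ge1-\frac1k .
\end{equation}

\emph{Finite components.} Let $Q$ be a finite component of $S$ which does not meet $N$. Then $g\le t/M$ on $\partial Q$. Regard $F=(v_x)_{x\in Q}$ as a vector in $l^2(Q)\otimes l^2(T)$. By Lemma \ref{lem:equation}, for each $y\in Q$,
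\[
 \norm{((H_Q-E)F)(y)}\le B\sqrt{t/M}<\gamma^k\norm{F(y)} .
\]
Hence $Q$ is resonant. If $S^*$ denotes the union of the resonant finite components of $S$, we conclude that
\begin{equation}\label{eq:components}
 \kappa(S)\le\kappa(S^*)+\dens(N).
\end{equation}

\emph{The count.} By \eqref{eq:substochastic} and mass transport,
\[
 \dens(S)\ge\frac12\,\Ex\Bigl[\one_{o\in S}\sum_{y\in S,\,y\sim o}(p_{oy}+p_{yo})\Bigr]
 +\Ex\Bigl[\one_{o\in\partial S}\sum_{x\in S,\,x\sim o}p_{xo}\Bigr].
\]
By Lemma \ref{lem:edge} and the inequality $K\Delta/(4t)\le1/k$, the first term is at least
\[
 \tfrac12\Ex[\one_{o\in S}\deg_So]-\tfrac1k\dens(S)=\sigma(S)+\dens(S)-\kappa(S)-\tfrac1k\dens(S).
\]
By \eqref{eq:atboundary}, the second is at least $(1-\frac1k)\dens(\partial S)-\dens(N)$. With \eqref{eq:components} we obtain
\begin{equation}\label{eq:count}
 \sigma(S)+\bigl(1-\tfrac1k\bigr)\dens(\partial S)-\kappa(S^*)\le\tfrac1k\dens(S)+2(\Delta+1)\dens(D).
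\end{equation}
The proposition follows once we show that the left side is at least $\frac2k\dens(S)-q_L$.

In case \ref{case:cheeger}, each component of $S^*$ has at least $\Delta+1$ boundary edges. By \eqref{eq:beta},
\[
 \kappa(S^*)\le\frac{\beta(S)}{\Delta+1}\le\frac{\Delta}{\Delta+1}\dens(\partial S).
\]
Here $q_L=0$, and $k\ge2(\Delta+1)$. So by Lemma \ref{lem:iso} the left side of \eqref{eq:count} is at least
\[
 \sigma(S)+\frac{\dens(\partial S)}{2(\Delta+1)}\ge\frac{h\dens(S)}{4\Delta(\Delta+1)}=\frac2k\dens(S).
\]

In cases \ref{case:leafless} and \ref{case:liouville} we have $\kappa(S^*)\le\dens(S)/k$. By Lemma \ref{lem:iso} the left side of \eqref{eq:count} is at least
\[
 \sigma(S)+\frac12\dens(\partial S)-\frac1k\dens(S)\ge\frac h{4\Delta}\bigl(\dens(S)-q_L\bigr)-\frac1k\dens(S).
\]
Since $3/k\le h/(4\Delta)\le1$, this suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

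Fix $n\ge1$. For $0\le j\le n$, let $S_j$ be the smallest $M^j$-closed set which contains $\{x:g_x>M^{2n}\}$. It consists of the vertices that can be reached from the latter set by steps of length at most $2$ inside $\{x:g_x>M^j\}$. These sets are invariant.

\begin{lemma}\label{lem:large}
In cases \ref{case:leafless} and \ref{case:liouville}, every component of $S_j\cup\partial S_j$ has at least $n$ vertices.
\end{lemma}

\begin{proof}
Each component contains a vertex $x_0$ with $g_{x_0}>M^{2n}$.

In case \ref{case:leafless} we construct a path $x_0,x_1,\dots,x_{n+1}$ without backtracking such that
\[
 \max(g_{x_i},g_{x_{i+1}})>M^{2n-i}\qquad(0\le i\le n).
\]
Let $x_1$ be any neighbor of $x_0$. Suppose that $x_{i+1}$ has been chosen, with $i<n$, and put $s=M^{2n-i-1}$. If $g_{x_{i+1}}>s$, continue along any new edge; there is one because $\deg x_{i+1}\ge2$. Otherwise $g_{x_i}>Ms$. Then some other neighbor of $x_{i+1}$ has $g>s$, since otherwise Lemma \ref{lem:equation} would give $\sqrt{Ms}/K<B\sqrt s$. We take this neighbor as $x_{i+2}$. Among any two consecutive vertices of the path, one has $g>M^j$. So the path lies in $S_j\cup\partial S_j$.

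In case \ref{case:liouville}, let $Q\subset S_j$ be the component of $x_0$ in $\{x:g_x>M^n\}$. We may assume that it is finite, with $m$ vertices. For $F=(v_x)_{x\in Q}$ we have $\norm F>M^n$, while Lemma \ref{lem:equation} gives $\norm{(H_Q-E)F}\le\sqrt m\,BM^{n/2}$. Therefore
\[
 \gamma^m\le\dist(E,\spec H_Q)\le(2B)^mM^{-n/2}.
\]
As $M\ge(2B/\gamma)^2$, this forces $m\ge n$.
\end{proof}

For $1\le j\le n$ we apply Proposition \ref{prop:growth} to $S_j$ with $t=M^j$. We take $L=1$ in case \ref{case:cheeger}, where all $q_L$ vanish, and $L=n$ otherwise. The corresponding set $D$ lies in $S_{j-1}\setminus S_j$, so
\[
 \dens(S_{j-1})-q_n/\theta\ge(1+\theta)\bigl(\dens(S_j)-q_n/\theta\bigr).
\]
Since $\dens(S_0)\le1$, it follows that
\[
 \Prob(g_o>M^{2n})\le\dens(S_n)\le(1+\theta)^{-n}+q_n/\theta\le C_1e^{-c_1n},
\]
where $C_1\ge1$ and $c_1>0$ depend only on $\Delta$, $h$ and $b$. The resulting bound is trivially true for $n=0$ as well.

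Take $n=\lfloor\log(1/\eta)/(4\log M)\rfloor$, so that $t=M^{2n}\le\eta^{-1/2}$. Then \eqref{eq:reduction} gives
\[
 \mu([E-\eta,E+\eta])\le2\eta^{1/2}+2C_1e^{c_1}\eta^{c_1/(4\log M)} .
\]
Finally, $\log M\le C_2\log(1/\gamma)$ with $C_2=C_2(\Delta,K,h)$, because $\gamma\le\frac12$. This proves Theorem \ref{thm:general}. \qed

\section{Algebraic and Liouville energies}\label{sec:algebraic}

From now on $H=A$ is the adjacency operator. The next lemma is the determinant bound of \cite{Lueck,DLMSY}, in the sofic setting of \cite{Thom}. We include its short proof.

\begin{lemma}\label{lem:det}
Let $(T,o)$ be a unimodular tree with degrees at most $\Delta$, and let $\lambda\in\Sigma_k$. Then for $0<\eta<1$,
\[
 \mu\bigl(\{x:0<\abs{x-\lambda}<\eta\}\bigr)\le\frac{k\log(\Delta+k)}{\log(1/\eta)} .
\]
\end{lemma}

\begin{proof}
By \cite{Elek,BLS}, $(T,o)$ is a local limit of finite graphs with degrees at most $\Delta$. Their eigenvalue distributions converge weakly to $\mu$. The set in question is open, so it suffices to treat the adjacency matrix $A$ of such a graph, say with $n$ vertices.

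Let $\Pi$ be the product of the non-zero eigenvalues of $A-\lambda$. Up to sign, it is a coefficient of the characteristic polynomial of $A-\lambda$, hence a non-zero element of $\Z[\lambda]$. The algebraic integer $\lambda$ has at most $k$ conjugates $\lambda'$, all of modulus at most $k$. The embedding $\lambda\mapsto\lambda'$ takes $\Pi$ to the corresponding product for $A-\lambda'$, whose modulus is at most $(\Delta+k)^n$. The norm of $\Pi$ is a non-zero integer, so $\abs\Pi\ge(\Delta+k)^{-(k-1)n}$.

If $m$ eigenvalues $x$ of $A$ satisfy $0<\abs{x-\lambda}<\eta$, then $\abs\Pi\le\eta^m(\Delta+k)^n$. Comparing the two bounds gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We may assume that $\Lambda=\log(1/\eta)$ is large. Put $\gamma=\exp(-c\Lambda/\log\Lambda)$, with $c$ as in \eqref{eq:holder}, so that $\eta\le\gamma\le\frac14$. If $\dist(E,\Sigma)\ge\gamma$, then \eqref{eq:holder} gives the bound $C/\Lambda$. Otherwise $[E-\eta,E+\eta]\subset(\lambda-2\gamma,\lambda+2\gamma)$ for some $\lambda\in\Sigma$, and Lemma \ref{lem:det} gives the bound $C'/\log(1/(2\gamma))=O(\log\Lambda/\Lambda)$.
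\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perc}]
The second statement implies the first by Lemma \ref{lem:gw} and case \ref{case:liouville} of Theorem \ref{thm:general}.

For the converse, let $\lambda$ be an eigenvalue of a tree $Q$ with $m$ vertices and degrees at most $\Delta$. At some vertex $x$ of $Q$, the spectral measure of $\delta_x$ gives $\lambda$ mass at least $1/m$. The rooted cluster is isomorphic to $(Q,x)$ with probability at least $p^m(1-p)^{\Delta m}$. So $\mu(\{\lambda\})\ge\varepsilon^m$ for a constant $\varepsilon>0$. The first statement then gives $\varepsilon^m\le C\abs{E-\lambda}^\alpha$, which implies the second.

Finally, let $E$ be algebraic and not an atom, and let $f\in\Z[x]$ be irreducible with $f(E)=0$. We have just seen that $E$ is not an eigenvalue of the integer matrix $A_Q$. Hence none of its conjugates is, and $\abs{\det f(A_Q)}\ge1$. Choose $W\ge1$ which bounds $\abs f$ and $\abs{f'}$ on an interval containing $E$ and $[-\Delta,\Delta]$. Then
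\[
 1\le\abs{f(\lambda)}\,W^{m-1}\le\abs{E-\lambda}\,W^m,
\]
which is the second statement.
\end{proof}

\section{Finite graphs of large girth}\label{sec:finite}

Theorem \ref{thm:main} is uniform over all unimodular trees with the given degree bounds, so it has a deterministic consequence.

\begin{corollary}
Let $\Gamma$ be a simple graph with $n$ vertices, girth $\ell$, and degrees between $d\ge3$ and $\Delta$. Let $E$ and $\gamma$ be as in Theorem \ref{thm:main}, and let $0<\eta\le1$. The number of eigenvalues of $\Gamma$ in $[E-\eta,E+\eta]$, counted with multiplicity, is at most
\[
 C\,n\,(\eta+1/\ell)^{c/\log(1/\gamma)},
\]
where $C,c>0$ depend only on $\Delta$.
\end{corollary}

\begin{proof}
The universal cover of $\Gamma$, rooted above a uniformly chosen vertex, is unimodular. Closed walks of length less than $\ell$ lift to closed walks. So the spectral measure $\mu$ of the cover has the same moments of order less than $\ell$ as the eigenvalue distribution of $\Gamma$.

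We may assume $\abs E\le\Delta+1$. Put
\[
 m=\min\bigl(\lfloor(\ell-1)/2\rfloor,\lfloor\eta^{-2}\rfloor\bigr),\qquad
 f(x)=\Bigl(1-\frac{(x-E)^2}{(2\Delta+1)^2}\Bigr)^m .
\]
Then $\deg f<\ell$, $0\le f\le1$ on $[-\Delta,\Delta]$, and $f\ge\frac12$ on $[E-\eta,E+\eta]$. So the number of eigenvalues in question is at most
\[
 2n\int f\,d\mu\le2n\,\mu\bigl([E-m^{-1/4},E+m^{-1/4}]\bigr)+2n\,e^{-\sqrt m/(2\Delta+1)^2}.
\]
Apply Theorem \ref{thm:main} and use $1/m\le4(\eta+1/\ell)$.
\end{proof}

\section{Examples}\label{sec:examples}

Our examples are mixtures of universal covers of finite connected multigraphs. Let $\Gamma$ be such a multigraph, with $N$ vertices, and let $\mu_\Gamma$ be the spectral measure of its universal cover, rooted above a uniformly chosen vertex.

Choose a possibly empty forest in $\Gamma$ and label its edges by $1$. Orient the remaining edges and label them by distinct free generators of a free group $F$; a reversed edge gets the inverse label. Let $A_{ij}\in\Z F$ be the sum of the labels of the edges from $i$ to $j$. Acting on $l^2(F)^N$, the matrix $A$ is the adjacency operator of a disjoint union of copies of the universal cover. Hence $\mu_\Gamma(I)=N^{-1}\tr_F\one_I(A)$, where $\tr_F$ is the von Neumann trace.

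If $W\subset l^2(F)^N$ is a closed $F$-invariant subspace with $\norm{(A-E)f}\le\eta\norm f$ for all $f\in W$, then the spectral projection of $[E-\eta,E+\eta]$ is injective on $W$. Therefore
\begin{equation}\label{eq:minmax}
 \mu_\Gamma([E-\eta,E+\eta])\ge N^{-1}\dim_FW .
\end{equation}

\subsection{A logarithmic singularity}

Logarithmic singularities go back to Dyson's random chain \cite{Dyson}; for group ring elements see \cite{Grabowski}. Our example uses a domain wall in a dimerized chain, as in \cite{SSH}.

We need the law of large numbers for free multiplicative convolution \cite[Theorem 2]{HM}. Let $\nu$ be a probability measure on $(0,\infty)$, not a point mass, with $S$-transform $S_\nu$. Then the image of $\nu^{\boxtimes n}$ under $x\mapsto x^{1/n}$ converges weakly to a probability measure which gives mass $t$ to $[0,1/S_\nu(t-1)]$ for each $0<t<1$.

Let $\nu$ be the law of $2+u+u^{-1}$ for a Haar unitary $u$. Its moments are $\binom{2j}j$, which gives $S_\nu(w)=(w+2)/(4(w+1))$. For $t=\frac25$ we get $1/S_\nu(t-1)=\frac87$. Consequently, for all large $n$,
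\begin{equation}\label{eq:lln}
 \nu^{\boxtimes n}\bigl(((8/7)^n,\infty)\bigr)\ge\tfrac{11}{20}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:examples}(1)]
Let $\Gamma_n$ have as vertices the $4n+5$ integers $j$ with $\abs j\le2n+2$. For $0\le j\le2n+1$, join $j$ to $j+1$ and $-j$ to $-j-1$, by two edges if $j$ is even and by one edge if $j$ is odd. Join $2n+2$ to $-(2n+2)$ by two edges. The vertex $0$ has degree $4$ and all others have degree $3$.

A Hamiltonian cycle of $\Gamma_n$ lifts to an invariant family of disjoint lines which covers all vertices of the universal cover. A unimodular tree with such a family has no spectral atoms \cite[Theorem 1.5]{BSV}. So $\mu_{\Gamma_n}$ has no atoms.

Label all edges by free generators. For $1\le i\le n$ put $X_i=-A_{2i,2i-1}^{-1}A_{2i,2i+1}$; note that $A_{2i,2i-1}$ is a group element. The $X_i$ involve disjoint sets of generators, so they are $*$-free, and each $X_i^*X_i$ has law $\nu$. Thus $P^*P$ has law $\nu^{\boxtimes n}$, where $P=X_1\cdots X_n$. By \eqref{eq:lln} there is a closed invariant subspace $U\subset l^2(F)$ with $\dim_FU\ge\frac{11}{20}$ on which $\norm{P\xi}^2\ge(8/7)^n\norm\xi^2$. Define $U'$ in the same way from the negative vertices.

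Given $(\xi,\xi')\in U\oplus U'$, define $f\in l^2(F)^{4n+5}$ as follows. Put $f_j=0$ for even $j$. Put $f_{2n+1}=\xi$ and $f_{2i-1}=X_if_{2i+1}$, and proceed likewise with $\xi'$ on the negative side. Then $Af$ vanishes except at $0$ and $\pm(2n+2)$.

The vectors $f$ of this form which also satisfy $(Af)_0=0$ make up a closed invariant subspace of dimension at least $\frac{11}{10}-1=\frac1{10}$. On this subspace,
\[
 \norm{Af}^2=\norm\xi^2+\norm{\xi'}^2\le(7/8)^n\bigl(\norm{f_1}^2+\norm{f_{-1}}^2\bigr)\le(7/8)^n\norm f^2 .
\]
With $\eta_n=(7/8)^{n/2}$, inequality \eqref{eq:minmax} gives, for an absolute constant $c>0$,
\[
 \mu_{\Gamma_n}([-\eta_n,\eta_n])\ge\frac1{10(4n+5)}\ge\frac c{\log(1/\eta_n)} .
\]
Choose large $n_1<n_2<\cdots$ with $\omega(\eta_{n_j})\le4^{-j}$, and let $T$ be the universal cover of $\Gamma_{n_j}$ with probability $2^{-j}$. This tree has the required properties.
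\end{proof}

\subsection{Small exponents}

The second example uses states bound to distant impurities, in the manner of Halperin's argument in \cite{ST}.

\begin{proof}[Proof of Proposition \ref{prop:examples}(2)]
Take the rooted tree of depth $L$ in which the root has $\Delta$ children and every other interior vertex has two. Join its leaves by a cycle. The resulting graph $\Gamma_L$ has degrees $3$ and $\Delta$, and at most $\Delta2^L$ vertices. Label the edges of the tree by $1$.

Put $r=(\Delta-2)^{-1/2}$ and $E=\Delta r=r^{-1}+2r$. The number $E^2=\Delta+2+4/(\Delta-2)$ is rational and not an integer. So $E$ is not an algebraic integer, and not an eigenvalue of a finite tree.

The function $\varphi(x)=r^{\mathrm{depth}(x)}$ satisfies the eigenvalue equation at all interior vertices. Let $f\in\varphi\otimes l^2(F)$, and let $f'$ be its restriction to the leaves. Then $(A-E)f=(A'-2r)f'$, where $A'$ is the part of $A$ which comes from the cycle. Since $\norm{A'}\le2$ and $\norm\varphi\ge1$,
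\[
 \norm{(A-E)f}\le\eta_L\norm f,\qquad\text{where }\eta_L=4\sqrt\Delta\,\Bigl(\frac2{\Delta-2}\Bigr)^{L/2}.
\]
By \eqref{eq:minmax}, $\mu_{\Gamma_L}([E-\eta_L,E+\eta_L])\ge\Delta^{-1}2^{-L}$.

Let $T$ be the universal cover of $\Gamma_L$ with probability proportional to $L^{-2}$. Then $\eta_L^{-\alpha}\mu([E-\eta_L,E+\eta_L])\to\infty$ for every $\alpha>2\log2/\log\frac{\Delta-2}2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12 (2007), 1454--1508.

\bibitem{BLS} I.~Benjamini, R.~Lyons and O.~Schramm. Unimodular random trees. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 359--373.

\bibitem{Bordenave} C.~Bordenave. Logarithmic regularity of spectral measures on infinite graphs. arXiv:2606.03006, 2026.

\bibitem{BSV} C.~Bordenave, A.~Sen and B.~Vir\'ag. Mean quantum percolation. \emph{J. Eur. Math. Soc.} 19 (2017), 3679--3707. Numbering as in arXiv:1308.3755.

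\bibitem{CP} D.~Chen and Y.~Peres. Anchored expansion, percolation and speed. With an appendix by G.~Pete. \emph{Ann. Probab.} 32 (2004), 2978--2995.

\bibitem{CS} W.~Craig and B.~Simon. Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices. \emph{Comm. Math. Phys.} 90 (1983), 207--218.

\bibitem{DLMSY} J.~Dodziuk, P.~Linnell, V.~Mathai, T.~Schick and S.~Yates. Approximating $L^2$-invariants, and the Atiyah conjecture. \emph{Comm. Pure Appl. Math.} 56 (2003), 839--873.

\bibitem{Dyson} F.~J. Dyson. The dynamics of a disordered linear chain. \emph{Phys. Rev.} 92 (1953), 1331--1338.

\bibitem{Elek} G.~Elek. On the limit of large girth graph sequences. \emph{Combinatorica} 30 (2010), 553--563.

\bibitem{GK} Z.~Gan and H.~Kr\"uger. Optimality of log H\"older continuity of the integrated density of states. \emph{Math. Nachr.} 284 (2011), 1919--1923.

\bibitem{Grabowski} {\L}.~Grabowski. Group ring elements with large spectral density. \emph{Math. Ann.} 363 (2015), 637--656.

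\bibitem{HM} U.~Haagerup and S.~M\"oller. The law of large numbers for the free multiplicative convolution. In \emph{Operator Algebra and Dynamics}, Springer Proc. Math. Stat. 58 (2013), 157--186.

\bibitem{Kesten} H.~Kesten. Symmetric random walks on groups. \emph{Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem{Lueck} W.~L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. \emph{Geom. Funct. Anal.} 4 (1994), 455--481.

\bibitem{LN} R.~Lyons and F.~Nazarov. Perfect matchings as IID factors on non-amenable groups. \emph{European J. Combin.} 32 (2011), 1115--1125.

\bibitem{Salez15} J.~Salez. Every totally real algebraic integer is a tree eigenvalue. \emph{J. Combin. Theory Ser. B} 111 (2015), 249--256.

\bibitem{Salez20} J.~Salez. Spectral atoms of unimodular random trees. \emph{J. Eur. Math. Soc.} 22 (2020), 345--363.

\bibitem{ST} B.~Simon and M.~Taylor. Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model. \emph{Comm. Math. Phys.} 101 (1985), 1--19.

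\bibitem{SSH} W.~P. Su, J.~R. Schrieffer and A.~J. Heeger. Solitons in polyacetylene. \emph{Phys. Rev. Lett.} 42 (1979), 1698--1701.

\bibitem{Thom} A.~Thom. Sofic groups and Diophantine approximation. \emph{Comm. Pure Appl. Math.} 61 (2008), 1155--1171.

\bibitem{Veselic} I.~Veseli\'c. Spectral analysis of percolation Hamiltonians. \emph{Math. Ann.} 331 (2005), 841--865.

\end{thebibliography}

\end{document}
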